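\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\tO}{{\widetilde O}}
\DeclareMathOperator{\Mul}{Mul}

\begin{document}

\title{The Circuit Complexity of Analytic and Entire Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that the number of Boolean gates needed to compute a bounded
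analytic function of $d$ variables to $n$ binary digits has exact order
$n^{d+1}/\log n$ in the worst case. This settles the analytic case of a
problem of Kolmogorov from 1962. We also find the exact order for
classes of entire functions of prescribed growth.

\section{Introduction and definitions}\label{sec:intro}
Let $I=[0,1]$ and let $d$ be a positive integer. All logarithms are to
base $2$. By a \emph{circuit} we mean a Boolean circuit whose gates are
arbitrary functions of two arguments, and its \emph{size} is the total
number of its inputs, gates and outputs. Suppose that a circuit receives
the first $m$ binary digits of each coordinate of $x\in I^d$, where
$1=0.111\ldots$ and the other dyadic rationals have terminating
expansions. Read its outputs as the sign and the digits of a binary
fixed point number. Then the circuit defines a step function
$g\colon I^d\to\R$. For continuous $f\colon I^d\to\R$ let $K_n(f)$ be
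the least size of a circuit, with any $m$, such that
\[
 |f(x)-g(x)|\le 2^{-n}\qquad\text{for all }x\in I^d.
\]
For a class $\cF$ of functions put $K_n(\cF)=\sup_{f\in\cF}K_n(f)$. This
is the $\varepsilon$-complexity of $\cF$ for $\varepsilon=2^{-n}$.
Kolmogorov \cite{Ko} introduced it in his address to the Stockholm
congress and posed the problem of finding its order of growth for the
standard classes of approximation theory.

There is a general lower bound in terms of the entropy $H_n(\cF)$, the
logarithm of the least number of balls of radius $2^{-n}$ in the uniform
norm that cover $\cF$. Taking into account the numbers of inputs, gates
and outputs and the position of the binary point, circuits of size at
most $K$, where $K\ge2$, define at most
\begin{equation}\label{equ:count}
 (K+1)^4(16K^2)^K\le 2^{10K\log K}
\end{equation}
step functions. Hence $K_n(\cF)\gg H_n(\cF)/\log H_n(\cF)$. For the usual
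classes of finite smoothness on an interval this is the true order; see
Ofman \cite{Of}, Asarin \cite{As} and Makovoz \cite{Ma}.

Now let $U\subset\C^d$ be a bounded open set containing $I^d$. Denote by
$\cA(U)$ the class of functions that are holomorphic on $U$, bounded
there by $1$, and real on $I^d$. Kolmogorov and Tikhomirov \cite{KT}
showed that the entropy of such a class has order $n^{d+1}$. Write
$\Mul(n)$ for the circuit size of the multiplication of two $n$-bit
integers. The classical estimates are the following.

\begin{thm}\label{thm:old} {\em (see \cite{Ko,As})}
For $d=1$ one has
\[
 \frac{n^2}{\log n}\ll K_n(\cA(U))\ll n\Mul(n).
\]
\end{thm}

The upper bound comes from evaluating an approximating polynomial of
degree $O(n)$. With the multiplication algorithm of Harvey and van der
Hoeven \cite{HH} it becomes $O(n^2\log n)$. No improvement in
multiplication can bring this scheme below $n^2$, because it writes down
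about $n$ intermediate results of about $n$ digits each, and we know of
no earlier bound of the form $o(n^2)$. Nor does it help to cut $I$ into
many pieces and look up a local polynomial, as one does for finite
smoothness: the total length of the local polynomials soon becomes much
larger than the entropy. The analytic class also figures in the notes of
Kolmogorov's seminar of 1981 published in \cite{SSV}. For the analogous
question about circuits whose gates are real functions we refer to
Gashkov \cite{Ga}.

We close the gap in Theorem~\ref{thm:old}, in any number of variables.

\medskip
\noindent{\bf Main Theorem.} {\em For every $d\ge1$ and every bounded
open set $U\subset\C^d$ containing $I^d$ we have, as $n\to\infty$,
\[
 K_n(\cA(U))\asymp\frac{n^{d+1}}{\log n}
 \asymp\frac{H_n(\cA(U))}{\log H_n(\cA(U))}.
\]
Further, there is a single function $f\in\cA(U)$ with
$K_n(f)\asymp n^{d+1}/\log n$.}

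\medskip
The new part is the upper bound. A circuit of this size has fewer gates
than the approximating polynomial has bits, so the polynomial must be
stored in the wiring with at most a constant factor of redundancy. In
section~\ref{sec:tables} we replace an integer polynomial by a table of
the same order of length, from which any of its values can be found by
reading a small part. Here we use the method of Kedlaya and Umans
\cite{KU}, which passes to many variables of low degree and applies the
Chinese remainder theorem. We also use Taylor expansion modulo prime
powers, an idea of Bhargava, Ghosh, Guo, Kumar and Umans \cite{BGGKU}.
The additional point is a choice of moduli for which the table grows by
only a constant factor. In section~\ref{sec:mass} we show that all the
required entries can be read for the price of reading one.
Sections~\ref{sec:poly} and~\ref{sec:proof} combine these results, and
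the last section treats entire functions.

\section{Tables for integer polynomials}\label{sec:tables}
In this section we construct the table and use it first at small integer
points and then at dyadic points with many digits.

We write $\tO(L)$ for $O(L\log^{O(1)}L)$ and use two standard facts.
First, a multitape Turing machine that runs for $L$ steps on inputs of a
given length can be simulated by a circuit of size $\tO(L)$ \cite{PF}.
Second, each of the following has circuits of size $\tO(L)$
\cite[Ch.~8--10]{GG}: addition, multiplication and division with
remainder of $L$-bit integers; the reduction of an $L$-bit integer modulo
fixed pairwise coprime moduli whose product has $O(L)$ bits; and the
inverse operation of Chinese remaindering. Constants that do not depend
on the input are always built into the circuit.

A \emph{table} is a string of bits. We say that a function is computed
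from a table \emph{with $r$ probes at cost $L$} if there are two circuits
of total size at most $L$ with the following property. The first computes
$r$ addresses from the input. The second computes the value of the
function from the input and the $r$ bits stored at these addresses.

Fix an integer $v\ge5$ and let $D$ be a sufficiently large power of $2$.
Implied constants in this section depend only on $v$. Let $\cP_v(D)$ be
the set of polynomials in $\Z[Y_1,\dots,Y_v]$ that have degree less than
$D$ in each variable and coefficients less than $D^D$ in absolute value.
The list of coefficients of such a polynomial takes about
$D^{v+1}\log D$ bits.

\begin{lem}\label{lem:moduli}
Let $\cL$ be the set of primes $\ell$ with $D^{1-1/v}<\ell\le D$. Put
\[
 \kappa=v(v^2+3),\qquad e_\ell=\lceil\kappa D/\ell\rceil,\qquad
 M=\prod_{\ell\in\cL}\ell^{e_\ell}.
\]
Then $\ell e_\ell=O(D)$ and $e_\ell^v=O(D)$ for all $\ell\in\cL$.
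Moreover
\[
 M>2D^{(v^2+2)D}\qquad\text{and}\qquad\log M=O(D\log D).
\]
\end{lem}
\begin{proof}
We have $\kappa D/\ell\le e_\ell\le(\kappa+1)D/\ell\le(\kappa+1)D^{1/v}$,
which gives the first two bounds. Mertens' formula
$\sum_{\ell\le X}(\log\ell)/\ell=\log X+O(1)$, summed over primes,
yields
\[
 \sum_{\ell\in\cL}\frac{\log\ell}{\ell}=\frac1v\log D+O(1).
\]
Therefore $(v^2+3)D\log D-O(D)\le\log M=O(D\log D)$.
\end{proof}

\begin{prop}\label{prop:small}
For every $F\in\cP_v(D)$ there is a table of $O(D^{v+1}\log D)$ bits from
which the function
\[
 z\longmapsto F(z),\qquad z\in\{0,1,\dots,D^v-1\}^v,
\]
is computed with $\tO(D^2)$ probes at cost $\tO(D^2)$.
\end{prop}
\begin{proof}
By the binomial theorem $F(Y+Z)=\sum_jF_j(Y)Z^j$, where $j$ runs over
multi-indices and $F_j\in\Z[Y_1,\dots,Y_v]$. The table lists, in
lexicographic order of $(\ell,a,j)$, the residues
\[
 F_j(a)\bmod\ell^{e_\ell},\qquad \ell\in\cL,\quad
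 a\in\{0,\dots,\ell-1\}^v,\quad j\in\{0,\dots,e_\ell-1\}^v,
\]
each written with $\lceil e_\ell\log\ell\rceil$ bits. By
Lemma~\ref{lem:moduli} its length is
\[
 \sum_{\ell\in\cL}(\ell e_\ell)^v\lceil e_\ell\log\ell\rceil
 =O(D^v\log M)=O(D^{v+1}\log D).
\]

Given $z$ and $\ell$, let $a$ be the vector of least nonnegative residues
of $z$ modulo $\ell$. All coordinates of $z-a$ are divisible by $\ell$,
so
\begin{equation}\label{equ:taylor}
 F(z)\equiv\sum_{0\le j_1,\dots,j_v<e_\ell}F_j(a)(z-a)^j
 \pmod{\ell^{e_\ell}}.
\end{equation}
The number of bits of the table that occur in these congruences is
\begin{equation}\label{equ:probes}
 \sum_{\ell\in\cL}e_\ell^v\lceil e_\ell\log\ell\rceil
 =O(D\log M)=O(D^2\log D).
\end{equation}
Each address is a fixed affine function of the relevant vector $a$ and
has $O(\log D)$ bits. Thus all addresses are computed at cost $\tO(D^2)$.
Horner's rule in each variable evaluates \eqref{equ:taylor} with
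$O(e_\ell^v)$ operations modulo $\ell^{e_\ell}$. By \eqref{equ:probes}
the total cost of this is again $\tO(D^2)$. Chinese remaindering now
gives $F(z)\bmod M$ at cost $\tO(D)$. Finally,
\[
 |F(z)|\le D^v\cdot D^D\cdot(D^v)^{vD}\le D^{(v^2+2)D}<M/2,
\]
so $F(z)$ is the residue of least absolute value.
\end{proof}

Since Proposition~\ref{prop:small} gives exact integer values, one table
serves to evaluate $F$ modulo every prime below $D^v$. This allows us to
pass to points with many digits. Put
\[
 B=D^{v-4},\qquad I_B=I\cap2^{-B}\Z.
\]

\begin{prop}\label{prop:large}
For every $F\in\cP_v(D)$ the exact value $F(y)$, $y\in I_B^v$, is computed
from the table of Proposition~\ref{prop:small} with at most $D^v$ probes
at cost $O(D^v)$.
\end{prop}
\begin{proof}
Write $y_i=2^{-B}\eta_i$ with $\eta_i\in\Z$. The total degree of $F$ is
less than $vD$, so $\Lambda=2^{vBD}F(y)$ is an integer. As $B\ge D$, we
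have
\[
 2|\Lambda|\le2^{vBD+1}D^{v+D}<2^{(v+1)BD}.
\]
By Chebyshev's estimates there is $X=O(BD)$ such that the product of the
odd primes $p\le X$ exceeds $2^{(v+1)BD}$ and has $O(BD)$ bits. Note that
$X<D^v$.

For all these primes compute the vectors $z^{(p)}\in\{0,\dots,p-1\}^v$
defined by $2^Bz_i^{(p)}\equiv\eta_i\pmod p$. This costs $\tO(BD)$. Then
\[
 \Lambda\equiv2^{vBD}F(z^{(p)})\pmod p.
\]
Find each integer $F(z^{(p)})$ by Proposition~\ref{prop:small}, reduce it
modulo $p$, and recover $\Lambda$ by Chinese remaindering. All addresses
depend only on $y$. There are $O(BD)$ primes, so the number of probes and
the cost are both $\tO(BD^3)=\tO(D^{v-1})$.
\end{proof}

\section{Simultaneous evaluation of a Boolean function}\label{sec:mass}
We now turn the probes into gates. A single probe is handled by the
following classical result.

\begin{thm}\label{thm:lup} {\em (Lupanov \cite{Lu})}
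Every Boolean function of $m$ variables has a circuit of size
$O(2^m/m)$.
\end{thm}

Uhlig \cite{Uh} showed that the same bound holds for evaluating the
function at $2^{o(m/\log m)}$ independent arguments. Holmgren and
Rothblum \cite{HR} can handle $2^m/m^3$ arguments, but with size
$O(2^m)$. We need exponentially many arguments and cannot afford the
extra factor $m$, so we include a proof of a suitable statement. It
iterates the Reed--Muller batch code of Ishai, Kushilevitz, Ostrovsky and
Sahai \cite{IKOS}, in which different requests are served along disjoint
lines.

Let $u\ge4$ be a power of $2$ and let $Q=2^k\ge2u$. Represent the
elements of the field $\F=\F_Q$ by $k$-bit strings in a polynomial basis.
Let $A\subset\F$ consist of the strings whose first $\log(2u)$ bits are
zero. Then $|A|=Q/(2u)$, and we identify $A$ with the set of strings of
length $\log|A|$. For integers $\mu\ge1$ and $s\ge0$ put
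\[
 \Omega_s=(A^u)^s\times\{0,1\}^\mu,\qquad \rho=Q^{u-2}.
\]
Let $L_s$ be the least number such that every function
$G\colon\Omega_s\to\F$ can be evaluated at $\rho^s$ independent arguments
by a circuit of size at most $L_s$.

\begin{lem}\label{lem:batch}
There is an absolute constant $c\ge1$ with the following property. If the
elements of $\Omega_s$ have at most $m$ bits, then
\[
 L_s\le Q^{us}\bigl(L_0+s(Q^um)^c\bigr).
\]
\end{lem}
\begin{proof}
Since $\rho\le Q^u$, it suffices by induction to prove that
\begin{equation}\label{equ:rec}
 L_i\le Q^uL_{i-1}+\rho^{i-1}(Q^um)^c\qquad(1\le i\le s).
\end{equation}
Write an argument of $G\colon\Omega_i\to\F$ as $(z,\omega)$ with
$z\in A^u$ and $\omega\in\Omega_{i-1}$. For each $\omega$ extend
$G(\,\cdot\,,\omega)$ by interpolation to a polynomial on $\F^u$ of degree
less than $|A|$ in each variable, and denote the extension by the same
letter. Its total degree is less than $Q/2$. Now $\sum_{t\in\F}t^j=0$ for
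$0\le j\le Q-2$, and $\F$ has characteristic $2$. Hence
\begin{equation}\label{equ:line}
 G(z,\omega)=\sum_{t\in\F\setminus\{0\}}G(z+t\theta,\omega)
 \qquad\text{for all }\theta\in\F^u.
\end{equation}

Divide the $\rho^i$ given arguments into $\rho^{i-1}$ groups of $\rho$,
and let $(z_1,\omega_1),\dots,(z_\rho,\omega_\rho)$ be one group.
Repetitions are allowed. We choose directions
$\theta_j\in\{1\}\times\F^{u-1}$ one after another so that the punctured
lines
\[
 \Gamma_j=\{z_j+t\theta_j:t\ne0\},\qquad 1\le j\le\rho,
\]
are pairwise disjoint. This is possible because the $Q^{u-1}$ candidates
for $\Gamma_j$ are pairwise disjoint, while the lines already chosen
contain fewer than $\rho Q=Q^{u-1}$ points. To each $z\in\F^u$ we assign
the argument $\omega_j$ if $z\in\Gamma_j$, and a fixed dummy argument if
$z$ lies on none of the lines. By \eqref{equ:line}, the $\rho$ required
values are sums of values of the functions $G(z,\,\cdot\,)$ at the
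assigned arguments.

The choice of the directions by exhaustive search, the assignment and the
final summation take time polynomial in $Q^um$, with an absolute
exponent. For a suitable $c$ they therefore add at most $(Q^um)^c$ to the
size for each group. Over all groups, each of the $Q^u$ functions
$G(z,\,\cdot\,)\colon\Omega_{i-1}\to\F$ is evaluated at $\rho^{i-1}$
arguments. This proves \eqref{equ:rec}.
\end{proof}

\begin{prop}\label{prop:mass}
Fix $0<\gamma<1$. Every function $\cT\colon\{0,1\}^m\to\{0,1\}$ can be
evaluated at $r\le2^{\gamma m}$ independent arguments by a circuit of
size $O_\gamma(2^m/m)$.
\end{prop}
\begin{proof}
We may assume that $m$ is large. Choose a power of two $u\ge4$ and an
integer $s$, depending only on $\gamma$, such that
\[
 \frac{(u-2)s}{u(s+c+1)}>\gamma.
\]
Put $k=\lfloor m/(u(s+c+1))\rfloor$ and $Q=2^k$. Then
$\rho^s=2^{k(u-2)s}\ge r$. Define the integer $h$ by $k/2<2^h\le k$, and
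put
\[
 \mu=m-h-us\log|A|\ge u(c+1)k-h.
\]
The set $\Omega_s$ consists of the strings of length $m-h$. Pack the
$2^h$ values of $\cT$ whose arguments share the same first $m-h$ bits
into one element of $\F$. This defines a function $G\colon\Omega_s\to\F$.
To evaluate $\cT$ it is enough to evaluate $G$ and select one bit, and the
$r$ selections need $rm^{O(1)}=O(2^m/m)$ gates.

By Theorem~\ref{thm:lup} we have $L_0=O(k2^\mu/\mu)$. Also
$\mu\asymp m$ and $k2^\mu\ge Q^{u(c+1)}$. Since $Q$ grows exponentially
with $m$, it follows that $s(Q^um)^c\le k2^\mu/\mu$. Lemma~\ref{lem:batch}
now gives
\[
 L_s\ll\frac{Q^{us}k2^\mu}{m}=(2u)^{us}\,\frac{k2^{m-h}}{m}
 <2(2u)^{us}\,\frac{2^m}{m}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:block}
Let $v$, $D$ and $B=D^{v-4}$ be as in section~\ref{sec:tables}. For every
$F\in\cP_v(D)$ there is a circuit of size $O_v(D^{v+1})$ that computes
$F(y)$ exactly for all $y\in I_B^v$.
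\end{cor}
\begin{proof}
Pad the table of Proposition~\ref{prop:large} to length $2^m$, where
$D^{v+1}\le2^m=O(D^{v+1}\log D)$, and regard it as a Boolean function of
the address. There are at most $D^v\le2^{\gamma m}$ probes, with
$\gamma=v/(v+1)$. By Proposition~\ref{prop:mass} they are all answered by
a circuit of size $O(2^m/m)=O(D^{v+1})$.
\end{proof}

\section{Circuits for real polynomials}\label{sec:poly}
Corollary~\ref{cor:block} concerns polynomials with short coefficients.
To apply it to long coefficients we treat the base in which they are
written as one more variable.

\begin{thm}\label{thm:poly}
Fix $d\ge1$ and $0<\delta<1$, and let $n^\delta\le N\le n^{1/\delta}$. If
$P\in\R[x_1,\dots,x_d]$ has degree less than $N$ in each variable and
coefficients at most $2^n$ in absolute value, then
\[
 K_n(P)=O_{d,\delta}\Bigl(\frac{nN^d}{\log n}\Bigr).
\]
\end{thm}
\begin{proof}
We may assume that $n$ is large. Fix an integer $w>7/\delta$ and let $D$
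be the power of $2$ with $n^{1/w}\le D<2n^{1/w}$. Put
\[
 v=w+5,\qquad W=D\log D,\qquad B=D^{v-4}=D^{w+1}.
\]
Then $2^W=D^D$, and
\begin{equation}\label{equ:param}
 D^7\le N,\qquad W\le WD^{w-2}\le n,\qquad B\ge nD.
\end{equation}

By a \emph{block} we mean a function of one variable of the form
\[
 b(t)=\sum_{0\le a<D^7}\ \sum_{0\le j<D^{w-2}}c_{a,j}\,t^a\,2^{-Wj},
 \qquad c_{a,j}\in\Z,\quad|c_{a,j}|<2^W.
\]
Writing $a$ and $j$ in base $D$, we obtain $F\in\cP_v(D)$ such that
\begin{equation}\label{equ:kron}
 b(t)=F\bigl(t,t^D,\dots,t^{D^6},\,
 2^{-W},2^{-WD},\dots,2^{-WD^{w-3}}\bigr).
\end{equation}
The last $w-2$ arguments are constants, and they lie in $I_B$ by
\eqref{equ:param}.

Each coefficient of $2^{-n}P$ has an expansion $\sum_{j\ge0}c_j2^{-Wj}$
whose digits are integers of the same sign with $|c_j|<2^W$. Keep the
first $JD^{w-2}$ digits, where $J=\lceil4n/(WD^{w-2})\rceil$. This changes
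the coefficient by at most $2^{W-4n}\le2^{-3n}$. Collect the digits into
groups of $D^{w-2}$ and the exponents of $x_1$ into groups of $D^7$. We
get
\begin{equation}\label{equ:blocks}
 \Bigl|2^{-n}P(x)-\sum_{\alpha=1}^S\lambda_\alpha(x)\,b_\alpha(x_1)\Bigr|
 \le N^d2^{-3n}\qquad(x\in I^d),
\end{equation}
where the $b_\alpha$ are blocks and the $\lambda_\alpha$ run through the
monomials
\[
 2^{-iWD^{w-2}}\,x_1^{jD^7}x_2^{k_2}\cdots x_d^{k_d},\qquad
 0\le i<J,\quad0\le j<\lceil N/D^7\rceil,\quad0\le k_2,\dots,k_d<N.
\]
By \eqref{equ:param} the two ceilings cost only constant factors, so
\begin{equation}\label{equ:S}
 S=J\lceil N/D^7\rceil N^{d-1}
 \ll\frac{n}{D^{w-1}\log D}\cdot\frac{N^d}{D^7}
 =\frac{nN^d}{D^{v+1}\log D}.
\end{equation}

Our circuit reads $B$ digits of each coordinate of $x$. For each $\alpha$
it computes $\lambda_\alpha(x)$ and the first seven arguments in
\eqref{equ:kron}, with $t=x_1$, by repeated squaring and multiplication.
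Every product is rounded down to $I_B$. This needs $\tO(B)$ gates. When
two numbers in $I$ are multiplied in this way, their errors add and at
most $2^{-B}$ is added for the rounding. All degrees are $n^{O(1)}$, so
the results have errors $n^{O(1)}2^{-B}$.

Next the circuit evaluates the polynomial $F$ belonging to $b_\alpha$
exactly at the computed point of $I_B^v$. By Corollary~\ref{cor:block}
this needs $O(D^{v+1})$ gates. It multiplies the result by the computed
value of $\lambda_\alpha(x)$ and adds the product to a running total.
These numbers have $O(BD)$ digits, so the last two operations need
$\tO(BD)=\tO(D^{v-3})$ gates.

On $I^v$ the polynomial $F$ and its first partial derivatives are bounded
by $2^WD^{v+1}$. Thus the sum in \eqref{equ:blocks} is obtained with error
at most $S\,2^Wn^{O(1)}2^{-B}$, which is less than $2^{-3n}$ by
\eqref{equ:param}. We have therefore computed $2^{-n}P(x)$ with error at
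most $(N^d+1)2^{-3n}\le2^{-2n}$, and moving the binary point gives $P(x)$
with error at most $2^{-n}$. By \eqref{equ:S} the size of the circuit is
$O(SD^{v+1})=O(nN^d/\log D)$. Since $\log D\ge(\log n)/w$, the theorem
follows.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}
For $z\in\C^d$ and a multi-index $k$ write $|z|=\max_i|z_i|$ and
$|k|=k_1+\dots+k_d$. We begin with the upper bound. Fix a positive integer
$\sigma$ such that $U$ contains the closed polydisc of radius
$2^{1-\sigma}$ about every point of $I^d$. Divide $I^d$ into
$2^{\sigma d}$ cubes $a+2^{-\sigma}I^d$. For $f\in\cA(U)$, Cauchy's
inequalities give
\[
 f(a+2^{-\sigma}t)=\sum_kc_kt^k,\qquad c_k\in\R,\quad|c_k|\le2^{-|k|}.
\]
Keep the terms with $k_i<2n$ for all $i$. The resulting polynomial differs
from the series by at most $d\,2^{d-2n}\le2^{-n-1}$ on $I^d$, if $n$ is
large. By Theorem~\ref{thm:poly}, applied with $n+1$ in place of $n$ and
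with $N=2n$, it can be computed to within $2^{-n-1}$ by a circuit of size
$O(n^{d+1}/\log n)$.

The first $\sigma$ digits of the coordinates of $x$ determine a cube
containing $x$, and the remaining digits are those of $t$. We run the
circuits for all the cubes and select the appropriate output. The number
of cubes does not depend on $n$, so
\begin{equation}\label{equ:upper}
 K_n(\cA(U))\ll n^{d+1}/\log n.
\end{equation}

The lower bound for the class is classical. We use a probabilistic form
of the counting argument, which also produces a single hard function and
will be needed again in the next section. Let $T_j$ be the Chebyshev
polynomials and put $\tau_k(z)=\prod_iT_{k_i}(2z_i-1)$. The recurrence
$T_{j+1}(\zeta)=2\zeta T_j(\zeta)-T_{j-1}(\zeta)$ shows that
$|T_j(\zeta)|\le(2|\zeta|+1)^j$. Hence
\begin{equation}\label{equ:cheb}
 |\tau_k(z)|\le(8R)^{|k|}\qquad\text{if }R\ge1\text{ and }|z|\le R.
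\end{equation}

\begin{lem}\label{lem:lower}
Let $a_k>0$ satisfy $\sum_ka_k<\infty$, and suppose that $\cF$ contains
all the functions
\[
 f_\xi=\sum_k\xi_ka_k\tau_k,\qquad-1\le\xi_k\le1.
\]
Let $N_n$ be integers such that, for all large $n$, we have
$1\le N_n\le n^{O(1)}$ and $a_k\ge2^{-n/2}$ whenever $\max_ik_i<N_n$. Then
$H_n(\cF)\gg nN_n^d$, and there is $f\in\cF$ such that
$K_n(f)\gg nN_n^d/\log n$ for all large $n$.
\end{lem}
\begin{proof}
Choose the $\xi_k$ independently and uniformly in $[-1,1]$. By
orthogonality, the coefficient of $\tau_k$ in a function is at most $2^d$
times its uniform norm on $I^d$. So if $f_\xi$ and $f_{\xi'}$ lie in one
ball of radius $2^{-n}$, then $|\xi_k-\xi'_k|\le2^{d+1-n/2}$ whenever
$\max_ik_i<N_n$. For large $n$ the probability that $f_\xi$ lies in a
given ball of this radius is therefore at most
\[
 \bigl(2^{d-n/2}\bigr)^{N_n^d}\le2^{-nN_n^d/3}.
\]
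This proves the bound for the entropy.

Put $K=\lfloor\beta nN_n^d/\log n\rfloor$. Since $\log K=O(\log n)$, we
can fix $\beta>0$ so that $10K\log K\le nN_n^d/6$ for all large $n$. By
\eqref{equ:count} the probability that $K_n(f_\xi)\le K$ is then at most
$2^{-n/6}$. By the Borel--Cantelli lemma, almost surely this happens for
only finitely many $n$.
\end{proof}

Choose $R\ge1$ such that $|z|\le R$ on $U$, and take
$a_k=2^{-d}(16R)^{-|k|}$. By \eqref{equ:cheb} every $f_\xi$ belongs to
$\cA(U)$. The lemma applies with $N_n=\lfloor n/(4d\log(16R))\rfloor$. It
gives $H_n(\cA(U))\gg n^{d+1}$ and a function $f\in\cA(U)$ with
$K_n(f)\gg n^{d+1}/\log n$. Conversely, \eqref{equ:count} and
\eqref{equ:upper} give $H_n(\cA(U))\ll n^{d+1}$. Together with
\eqref{equ:upper}, these estimates prove all assertions of the Main
Theorem.\qed

\begin{rem}
The theorem is unchanged if only the gates of a circuit are counted.
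Indeed, the functions in $\cA(U)$ are uniformly bounded and uniformly
Lipschitz on $I^d$. So all but $O(n)$ inputs can be set to zero, and all
but $O(n)$ outputs discarded, at the price of replacing $n$ by $n-O(1)$.
\end{rem}

\begin{rem}
Our argument determines the order of $K_n(\cA(U))$ but not its asymptotic
value, since constant factors are lost in Propositions~\ref{prop:small}
and~\ref{prop:mass}. We do not know whether $K_n\log H_n/H_n$ has a limit
for this class.
\end{rem}

\section{Entire functions}\label{sec:entire}
Theorem~\ref{thm:poly} allows the degree to be much smaller than the
precision, so it applies to smaller classes as well. Let
$\Phi\colon[2,\infty)\to[1,\infty)$ satisfy $\log\Phi(R)/\log R\to\infty$
as $R\to\infty$. Let $\cE(\Phi)$ be the class of entire functions $f$ on
$\C^d$, real on $\R^d$, such that $|f(z)|\le\Phi(R)$ whenever $R\ge2$ and
$|z|\le R$. Define
\[
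 \varphi(j)=\sup_{R\ge2}\bigl(j\log R-\log\Phi(R)\bigr)\qquad(j\ge0).
\]
This function is finite and convex, and it satisfies
\begin{equation}\label{equ:phi}
 \varphi(0)\le0,\qquad\varphi(j+h)\ge\varphi(j)+h\quad(h\ge0).
\end{equation}
For $n\ge1$ let $\nu(n)$ be the least integer $j\ge0$ with
$\varphi(j)\ge n$. By \eqref{equ:phi} we have $1\le\nu(n)\le n+O(1)$.

\begin{thm}\label{thm:entire}
Suppose that $\nu(n)\ge n^\delta$ for some $\delta>0$ and all large $n$.
Then
\[
 K_n(\cE(\Phi))\asymp\frac{n\,\nu(n)^d}{\log n}
 \asymp\frac{H_n(\cE(\Phi))}{\log H_n(\cE(\Phi))},
\]
and this order is attained by a single function in $\cE(\Phi)$.
\end{thm}
\begin{proof}
Let $n$ be large and write $\nu=\nu(n)$. By Cauchy's inequalities the
Taylor coefficients at the origin of any $f\in\cE(\Phi)$ satisfy
$|c_k|\le2^{-\varphi(|k|)}=O(1)$. Convexity gives
$\varphi(2\nu)\ge2\varphi(\nu)-\varphi(0)\ge2n$. By \eqref{equ:phi} the
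terms with $|k|\ge2\nu$ therefore contribute at most
\[
 \sum_{j\ge2\nu}(j+1)^d\,2^{-2n-(j-2\nu)}=O(n^d2^{-2n})
\]
on $I^d$. Apply Theorem~\ref{thm:poly} to the remaining polynomial, with
$n+1$ in place of $n$, with $N=2\nu$, and with a smaller $\delta$ if
necessary. We get $K_n(\cE(\Phi))\ll n\nu^d/\log n$, and then
\eqref{equ:count} gives $H_n(\cE(\Phi))\ll n\nu^d$.

For the lower bounds take $a_k=2^{-d}16^{-|k|}2^{-\varphi(|k|)}$. Since
$R^j2^{-\varphi(j)}\le\Phi(R)$ for $R\ge2$, it follows from
\eqref{equ:cheb} that all the functions $f_\xi$ of Lemma~\ref{lem:lower}
lie in $\cE(\Phi)$. Suppose that $|k|\le(\nu-1)/36$. As $\varphi$ is
increasing and convex, with $\varphi(0)\le0$ and $\varphi(\nu-1)<n$, we
have $\varphi(|k|)\le n/36$. Also $4|k|\le8n/36$, because $\nu\le2n$. Thus
$a_k\ge2^{-d-n/4}\ge2^{-n/2}$. Lemma~\ref{lem:lower} applies with
$N_n=\lfloor(\nu-1)/(36d)\rfloor\asymp\nu$ and gives the matching lower
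bounds.
\end{proof}

\begin{eg}
For functions of finite order $\lambda>0$ take $\Phi(R)=2^{R^\lambda}$.
Then $\varphi(j)\asymp j\log j$ for large $j$, so $\nu(n)\asymp n/\log n$
and
\[
 K_n(\cE(\Phi))\asymp\Bigl(\frac{n}{\log n}\Bigr)^{d+1}.
\]
\end{eg}

\begin{eg}
Let $\Phi(R)=2^{(\log R)^\lambda}$ with $\lambda>1$. Then
$\varphi(j)\asymp j^{\lambda/(\lambda-1)}$ for large $j$, so
$\nu(n)\asymp n^{1-1/\lambda}$ and
\[
 K_n(\cE(\Phi))\asymp\frac{n^{1+d(1-1/\lambda)}}{\log n}.
\]
The value $\lambda=2$ is the scale of growth of the $q$-exponential
$\prod_{j\ge0}(1+q^jz)$, $0<q<1$. In one variable the complexity of the
corresponding class has order $n^{3/2}/\log n$.
\end{eg}

\begin{thebibliography}{99}

\bibitem{As} E.~A.~Asarin, \emph{On the complexity of uniform
approximations of continuous functions}, Uspekhi Mat. Nauk \textbf{39}
(1984), no.~3, 157--169.

\bibitem{BGGKU} V.~Bhargava, S.~Ghosh, Z.~Guo, M.~Kumar and C.~Umans,
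\emph{Fast multivariate multipoint evaluation over all finite fields},
Proc. 63rd IEEE Symposium on Foundations of Computer Science, 2022.

\bibitem{Ga} S.~B.~Gashkov, \emph{On the complexity of an approximative
realization of functional compacts in some spaces and the existence of
functions with given order conditions of their complexity}, Fundam.
Prikl. Mat. \textbf{2} (1996), no.~3, 675--774.

\bibitem{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern Computer
Algebra}, 3rd ed., Cambridge University Press, 2013.

\bibitem{HH} D.~Harvey and J.~van der Hoeven, \emph{Integer multiplication
in time $O(n\log n)$}, Ann. of Math. \textbf{193} (2021), 563--617.

\bibitem{HR} J.~Holmgren and R.~Rothblum, \emph{Linear-size Boolean
circuits for multiselection}, Proc. 39th Computational Complexity
Conference, 2024.

\bibitem{IKOS} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai,
\emph{Batch codes and their applications}, Proc. 36th ACM Symposium on
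Theory of Computing, 2004, 262--271.

\bibitem{KU} K.~S.~Kedlaya and C.~Umans, \emph{Fast polynomial
factorization and modular composition}, SIAM J. Comput. \textbf{40}
(2011), 1767--1802.

\bibitem{Ko} A.~N.~Kolmogorov, \emph{Different approaches to the
estimation of the complexity of approximate definition and calculation of
functions}, Proc. International Congress of Mathematicians (Stockholm,
1962), Institut Mittag-Leffler, 1963.

\bibitem{KT} A.~N.~Kolmogorov and V.~M.~Tikhomirov,
\emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in
functional spaces}, Uspekhi Mat. Nauk \textbf{14} (1959), no.~2, 3--86.

\bibitem{Lu} O.~B.~Lupanov, \emph{On a method of circuit synthesis}, Izv.
Vyssh. Uchebn. Zaved. Radiofiz. \textbf{1} (1958), 120--140.

\bibitem{Ma} Y.~Makovoz, \emph{On the Kolmogorov complexity of functions
of finite smoothness}, J. Complexity \textbf{2} (1986), 121--130.

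\bibitem{Of} Yu.~P.~Ofman, \emph{On the approximate realization of
continuous functions by automata}, Dokl. Akad. Nauk SSSR \textbf{152}
(1963), 823--826.

\bibitem{PF} N.~Pippenger and M.~J.~Fischer, \emph{Relations among
complexity measures}, J. ACM \textbf{26} (1979), 361--381.

\bibitem{SSV} A.~Semenov, A.~Shen and N.~Vereshchagin, \emph{Kolmogorov
last discovery? (Kolmogorov and algorithmic statistics)},
arXiv:2303.13185.

\bibitem{Uh} D.~Uhlig, \emph{Networks computing Boolean functions for
multiple input values}, in: Boolean Function Complexity, London Math.
Soc. Lecture Note Ser. 169, Cambridge University Press, 1992, 165--173.

\end{thebibliography}

\end{document}
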